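# Prime geodesic theorems with error terms and Patterson–Sullivan densities in rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed rank one manifold of nonpositive curvature and $F$ a Hölder potential with a pressure gap. We prove the weighted Margulis formula for closed geodesics, with a polynomial error term in every dimension and an exponential error term on surfaces. We also construct Patterson–Sullivan densities for $F$ with no additional hypothesis.

## 1. Introduction

Let $M=X/\Gamma$ be a closed connected $C^\infty$ rank one manifold of nonpositive curvature, with $\dim M\ge2$ and universal cover $X$. Let $g^t$ be the geodesic flow, and let Reg and Sing be the sets of regular and singular vectors. Throughout, $F:SM\to\mathbb R$ is $\alpha$-Hölder and satisfies the pressure gap condition
$$P(\mathrm{Sing},F)<P(F)=:P. \tag{1.1}$$
By Burns, Climenhaga, Fisher and Thompson [BCFT, Theorem A], $F$ has a unique equilibrium state, and this measure has full support. The potential $F=0$ always satisfies (1.1) [Kn].

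Let $\mathcal C$ contain exactly one oriented closed geodesic from each nontrivial free homotopy class. Write $\ell(c)$ for length, and put
$$N_F(T)=\sum_{c\in\mathcal C,\ \ell(c)\le T}e^{\int_cF}.$$

### Previous results

In negative curvature, the formula $N_F(T)\sim e^{PT}/(PT)$ for $P>0$ is classical [Ma, PP, PPS]. For $F=0$, Pollicott and Sharp used Dolgopyat's estimates [Do] to obtain an exponential error term on negatively curved surfaces [PS1], and a polynomial one for weak-mixing transitive Anosov flows [PS2].

In rank one, Ricks [Ri] proved the asymptotic formula for $F=0$, without an error term. See [CKW] for an extension to certain manifolds without conjugate points. For general $F$, [BCFT, Proposition 6.4] bounds the weighted count in a length window between constant multiples of $e^{PT}/T$ and $e^{PT}$.

The strongest weighted results I know are those of Wu [Wu]. He constructs a Patterson–Sullivan density under either of two extra hypotheses:

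- (A) a purely exponential lower bound for weighted orbit sums;
- (B) constancy of $F$ near Sing.

Given such a density and $P>0$, he proves
$$1\le\liminf_{T\to\infty} PTe^{-PT}N_F(T)\le\limsup_{T\to\infty} PTe^{-PT}N_F(T)\le C,$$
where $C$ may be infinite. He expects that $C=1$.

### New results

**Theorem A.** *Assume (1.1). There is $\delta>0$ such that the following statements hold with*
$$\mathcal E(T)=T^{-\delta}\ \text{ in general},\qquad \mathcal E(T)=e^{-\delta T}\ \text{ if }\dim M=2.$$

1. *Uniformly in $h\in[0,1]$,*
$$\sum_{c\in\mathcal C,\ T<\ell(c)\le T+h}\ell(c)\,e^{\int_c(F-P)}=h+O(\mathcal E(T)).$$
2. *If $P>0$, then*
$$N_F(T)=\operatorname{li}(e^{PT})\big(1+O(\mathcal E(T))\big),\qquad \operatorname{li}(y)=\int_2^y\frac{dt}{\log t}.$$

*Both statements also hold if only the prime geodesics in $\mathcal C$ are counted.*

Thus $C=1$, with neither (A) nor (B) assumed. To my knowledge, the error terms are new even for $F=0$. In particular, every closed nonpositively curved surface of negative Euler characteristic satisfies
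$$N_0(T)=\operatorname{li}(e^{h_{\rm top}T})+O\big(e^{(h_{\rm top}-\delta)T}\big).$$
Flat cylinders are allowed.

Write $\int_p^q$ for integration along the geodesic segment $[p,q]$, and $c_{p\xi}$ for the ray from $p$ to $\xi\in\partial X$. Let $b_\xi$ be a Busemann function at $\xi$. Put $F_0=F-P$. The Gibbs cocycle is
$$C_\xi(p,q)=\lim_{t\to\infty}\Big(\int_q^{c_{q\xi}(t+b_\xi(q))}F_0-\int_p^{c_{p\xi}(t+b_\xi(p))}F_0\Big),$$
whenever this limit exists.

**Theorem B.** *Assume (1.1). There are finite, fully supported, mutually equivalent measures $(\mu_p)_{p\in X}$ on $\partial X$ such that $C_\xi$ exists for almost every $\xi$, and*
$$\gamma_*\mu_p=\mu_{\gamma p}\quad(\gamma\in\Gamma),\qquad \frac{d\mu_p}{d\mu_q}(\xi)=e^{-C_\xi(p,q)}.$$

This removes (A) and (B) from [Wu, Theorem A]. It also supplies the density assumed in [Wu, Theorem B], which constructs the equilibrium state from boundary measures. Our proofs do not use the results of [Wu].

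### Method

We construct an open Markov rectangle by adapting the nice sets of one-dimensional dynamics [RL]. Because it is open, the orbits avoiding it have smaller pressure. A second inducing at Pliss times gives a full shift with bounded distortion and exponential tails, in the spirit of [Yo]. Liao and Tong [LT] count periodic points of surface diffeomorphisms by a related reduction to a full shift.

We then prove quantitative non-integrability geometrically and apply Dolgopyat's method. The use of recurrence to good scales follows an idea found in [TZ].

Constants $C$ and $\kappa'>0$ may change from line to line. The symbol $\asymp$ means comparability up to uniform constants.

## 2. An open Markov rectangle

We use the following standard facts [Ba]. Unit tangent bundles carry the Sasaki metric, and $\mathsf v^\pm$ are the endpoints of the geodesic of $\mathsf v$.

- The distance between two geodesics, and the distance from a geodesic to a line, are convex functions of time.
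- Bounded Jacobi fields are parallel, and distinct parallel lines bound a flat strip.
- Regular closed geodesics exist, and $\Gamma$ acts minimally on $\partial X$.
- If $\mathsf v$ is regular, each pair $(\eta,\xi)$ near $(\mathsf v^-,\mathsf v^+)$ is joined by a unique geodesic. This geodesic is regular and depends continuously on $(\eta,\xi)$.

By convexity, if two segments of length at most $T$ have corresponding endpoints within distance $r\le4$, then their $F_0$-integrals differ by at most $C(1+T)r^\alpha$.

**Lemma 2.1.** *Let $\mathcal K\subset\mathrm{Reg}$ be compact and let $\theta>0$. For all sufficiently large $L$, the following holds. If $c,c'$ are geodesic lines in $X$ and $\dot c(0)$ projects into $\mathcal K$, then $f(t)=d(c(t),c')$ satisfies*
$$\min\{1,f(0)\}\le\theta\max\{f(-L),f(L)\}.$$

*Proof.* Otherwise there are pairs $c_n,c_n'$ and $L_n\to\infty$ with
$$m_n:=\max_{[-L_n,L_n]}f_n<\theta^{-1}\min\{1,f_n(0)\}.$$
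We may assume that $\dot c_n(0)\to\mathsf v\in\mathrm{Reg}$ and $m_n\to m$.

If $m>0$, a limit of $c_n'$ is a distinct line parallel to the geodesic of $\mathsf v$. This is impossible for a regular vector.

If $m=0$, parametrize $c_n'$ so that $d(\dot c_n(0),\dot c_n'(0))\le Cm_n$. In a chart, divide the difference of these vectors by $m_n$ and pass to a limit. This gives a Jacobi field whose normal part has norm $\lim f_n(t)/m_n$. That norm is at most $1$ for all $t$, and at least $\theta$ at $t=0$. This again contradicts regularity. ∎

### The section

Take a regular periodic vector. Choose $\mathsf v_0\in SX$ close to a lift of it, with the same forward endpoint, but off its orbit. By Lemma 2.1, the forward orbit of $\mathsf v_0$ in $SM$ converges to the periodic orbit. Thus $\mathsf v_0$ is regular and is not forward recurrent.

Let $o$ be the footpoint of $\mathsf v_0$. If $\dim M=2$, we arrange that the curvature at $o$ is negative. Put $|\gamma|=d(o,\gamma o)$ and normalize $b_\xi(o)=0$.

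Let $\mathcal H$ be the set of tangent vectors to geodesics at their closest point to $o$. It is a smooth transversal to the flow. Hence there is $C_0\ge1$ such that, for $\dot c(0),\dot c'(0)\in\mathcal H$ near $\mathsf v_0$,
$$d(\dot c(0),\dot c'(0))\le C_0\max_{|t|\le1}d(c(t),c'). \tag{2.1}$$
Fix a compact neighbourhood $\mathcal K\subset\mathrm{Reg}$ of $g^{[-1,1]}\mathsf v_0$. Take $L\ge100$ from Lemma 2.1 with $\theta=1/(10C_0)$, and fix a sufficiently small $\epsilon_0>0$.

Let $U^\pm$ be small compact neighbourhoods of $\mathsf v_0^\pm$. For $(\eta,\xi)\in U^-\times U^+$, let $\mathsf v(\eta,\xi)\in\mathcal H$ be tangent to the geodesic $(\eta,\xi)$.

Say that a geodesic *passes* $\gamma\in\Gamma$ if its endpoints lie in $\gamma U^-\times\gamma U^+$. The passing time $t_\gamma$ is the time at which it is closest to $\gamma o$. By non-recurrence and convexity, we can choose $U^\pm$ so small that:

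- **(U1)** each $\mathsf v(\eta,\xi)$ is within $\epsilon_0$ of $\mathsf v_0$;
- **(U2)** passing times of distinct elements differ by at least $L+1$;
- **(U3)** no geodesic $(\eta,\mathsf v_0^+)$ with $\eta\in U^-$ passes any element after the identity $e$.

We repeatedly use the following consequence of convexity. Suppose a geodesic passes $\gamma_1,\gamma_2,\gamma_3$ in this order. Then every segment from $B(\gamma_1o,r)$ to $B(\gamma_3o,r)$ comes within $r+2\epsilon_0$ of $\gamma_2o$. The same holds for rays from $B(\gamma_1o,r)$ to the forward endpoint of the geodesic.

Call $\gamma$ *positive* if some geodesic passes $e$ and later $\gamma$. The direction from $o$ to $\gamma o$ is then close to $\mathsf v_0$, so every geodesic passing both elements passes them in this order. Define
$$\Gamma_+=\{\gamma\text{ positive}:\ \gamma U^+\subset U^+,\ \gamma^{-1}U^-\subset U^-\}.$$
The formula
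$$d_+(\xi,\xi')=\sup_{\eta\in U^-}d\big(\mathsf v(\eta,\xi),\mathsf v(\eta,\xi')\big)$$
defines a metric inducing the topology of $U^+$. Define $d_-$ on $U^-$ symmetrically.

**Lemma 2.2.**

1. *If $\gamma\in\Gamma_+$, then $\gamma$ is $\frac1{10}$-Lipschitz on $(U^+,d_+)$, and $\gamma^{-1}$ is $\frac1{10}$-Lipschitz on $(U^-,d_-)$.*
2. *There are open neighbourhoods $V^\pm\subset U^\pm$ of $\mathsf v_0^\pm$ such that every positive $\gamma$ with $\gamma U^+\cap V^+\ne\emptyset$ and $\gamma^{-1}U^-\cap V^-\ne\emptyset$ lies in $\Gamma_+$.*

*Proof.* (1) The geodesics $c=(\eta,\gamma\xi)$ and $c'=(\eta,\gamma\xi')$ both pass $e$ and $\gamma$. The function $f(t)=d(c(t),c')$ is nondecreasing. By (2.1), Lemma 2.1 and (U2),
$$d\big(\mathsf v(\eta,\gamma\xi),\mathsf v(\eta,\gamma\xi')\big)\le C_0f(t_e+1)\le\tfrac1{10}f(t_\gamma)\le\tfrac1{10}d_+(\xi,\xi').$$
The other assertion is symmetric.

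(2) Suppose that $\gamma_n$ are counterexamples for neighbourhoods shrinking to $\mathsf v_0^\pm$. If some $\gamma$ occurs infinitely often, then $\mathsf v_0^+\in\gamma U^+$. Positivity gives $\eta\in U^-\cap\gamma U^-$, and the geodesic $(\eta,\mathsf v_0^+)$ contradicts (U3). Hence $|\gamma_n|\to\infty$.

Choose $\eta_n\in U^-\cap\gamma_nU^-$. For $\xi\in U^+$, the geodesic $(\eta_n,\gamma_n\xi)$ passes $\gamma_n$, and by convexity it has earlier come within distance $1$ of $o$. So the ray from $o$ to $\gamma_n\xi$ comes within distance $2$ of $\gamma_no$. The visual diameter of $\gamma_nU^+$ therefore tends to zero, and $\gamma_nU^+\subset U^+$ for large $n$. Likewise $\gamma_n^{-1}U^-\subset U^-$ for large $n$, a contradiction. ∎

**Proposition 2.3.** *There are open neighbourhoods $R^\pm\subset V^\pm$ of $\mathsf v_0^\pm$ with the following property. If $\gamma$ is positive, $\gamma R^+$ meets $R^+$, and $\gamma^{-1}R^-$ meets $R^-$, then*
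$$\gamma\in\Gamma_+,\qquad\gamma R^+\subset R^+,\qquad\gamma^{-1}R^-\subset R^-.$$

*Proof.* Put $\Gamma'=\{\gamma\in\Gamma_+:\gamma^{-1}U^-\cap V^-\ne\emptyset\}$. We first show:

$(*)$ If $\beta\ne\gamma$ lie in $\Gamma'$ and $\beta V^+$ meets $\gamma V^+$, then $\beta^{-1}\gamma\in\Gamma'$ or $\gamma^{-1}\beta\in\Gamma'$.

Indeed, some geodesic passes both elements. By symmetry, suppose that $\gamma_1=\beta^{-1}\gamma$ is positive. The set $\gamma_1U^+$ meets $V^+$. The set $\gamma_1^{-1}U^-$ contains $\gamma_1^{-1}\beta^{-1}U^-=\gamma^{-1}U^-$, so it meets $V^-$. Lemma 2.2(2) proves $(*)$.

Let $R_0$ be the open $d_+$-ball of radius $r$ about $\mathsf v_0^+$, with $r$ so small that the ball of radius $2r$ lies in $V^+$. Set
$$R_{n+1}=R_0\cup\bigcup\{\gamma R_n:\gamma\in\Gamma',\ \gamma R_n\cap R_0\ne\emptyset\},\qquad R^+=\bigcup_nR_n.$$
These open sets increase. By Lemma 2.2(1), they stay in the ball of radius $2r$. By construction, if $\gamma\in\Gamma'$ and $\gamma R^+$ meets $R_0$, then $\gamma R^+\subset R^+$.

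We prove by induction on $m+n$ that $\gamma R^+\subset R^+$ whenever $\gamma\in\Gamma'$ and $\gamma R_m$ meets $R_n$. We may assume that $\gamma R_m$ misses $R_0$. It then meets some $\beta R_{n-1}$, where $\beta\in\Gamma'$ and $\beta R_{n-1}$ meets $R_0$. In particular $\beta R^+\subset R^+$, which settles the case $\gamma=\beta$. Otherwise $(*)$ leaves two cases.

- If $\beta^{-1}\gamma\in\Gamma'$, induction gives $\gamma R^+\subset\beta R^+\subset R^+$.
- If $\gamma^{-1}\beta\in\Gamma'$, induction gives $\beta R^+\subset\gamma R^+$. Then $\gamma R^+$ meets $R_0$, so it lies in $R^+$.

Construct $R^-$ symmetrically. An element $\gamma$ as in the statement lies in $\Gamma'$, and in its symmetric counterpart, by Lemma 2.2(2). ∎

### Itineraries

Say that a geodesic *visits* $\gamma$ if its endpoints lie in $\gamma R^-\times\gamma R^+$. Let $\mathcal S$ be the set of $\gamma$ such that some geodesic visits $e$ and later $\gamma$.

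Suppose that $\gamma=\gamma_1\cdots\gamma_n$ with all $\gamma_i\in\mathcal S$. By Proposition 2.3, the geodesics visiting $e$ and $\gamma$ are exactly those in $R^-\times\gamma R^+$. Each of them visits all the partial products in order.

It follows that $\mathcal S$ is a semigroup, freely generated by the set $A$ of its indecomposable elements. Indeed, the prefixes of any factorization of $\gamma$ into elements of $A$ are exactly the visits between $e$ and $\gamma$ of any one such geodesic. We identify elements of $\mathcal S$ with words in $A$.

For $w=a_1\cdots a_n$, put $\|w\|=\sum|a_i|$. By (U1) and (U2), $\|w\|/2\le|w|\le\|w\|$.

Finally, let $\mathcal O\subset SM$ be the projection of
$$\{g^t\mathsf v(\eta,\xi):(\eta,\xi)\in R^-\times R^+,\ 0<t<1\}.$$
This set is nonempty and open, and $\overline{\mathcal O}\subset\mathrm{Reg}$. Call a segment *idle* if its tangent vectors avoid $\mathcal O$ after its first unit of time. A segment with no visit in its interior is idle.

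## 3. Exponential tails and bounded distortion

Put $D_0=\operatorname{diam}M+1$. Let $W^*(\gamma)$ be the supremum of $e^{\int F_0}$ over segments from $B(o,D_0)$ to $B(\gamma o,D_0)$. Let $W(\gamma)$ be the same supremum over idle segments, with $\sup\emptyset=0$.

**Lemma 3.1.** *The series $\sum_\gamma W^*(\gamma)e^{-s|\gamma|}$ converges for $s>0$ and diverges for $s<0$. There is $\epsilon>0$ with $\sum_\gamma W(\gamma)e^{4\epsilon|\gamma|}<\infty$.*

*Proof.* For each $\gamma$ with $n\le|\gamma|<n+1$, choose a segment realizing at least half of the supremum. Fix a small $r>0$. If two initial vectors stay $r$-close in $SM$ for time $n$, then $\gamma'\in\Phi\gamma\Phi$ for a fixed finite set $\Phi\subset\Gamma$. So the initial vectors split into a bounded number of $(n,r)$-separated sets.

The proof of the variational principle [Wa, Theorem 9.10] gives an invariant limit $m$ of weighted empirical measures of these segments such that $h_m(g^1)+\int F_0\,dm$ is at least the exponential growth rate of the sums. For $W^*$, this rate is therefore at most $0$. For $W$, we also have $m(\mathcal O)=0$. Thus $m$ is not the equilibrium state, and the rate is negative.

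Conversely, lift the orbit segments of a $(T,r)$-separated set so that they start in $B(o,D_0)$. By convexity, at most $C(r)$ of them end in any one ball $B(\gamma o,D_0)$. So the growth rate for $W^*$ is at least $P(F_0)=0$. ∎

### Blocks

Fix a large $K$. A *gap* in a word is a position between two letters or at an end. Call a gap *good* if, for every $i$, the $i$ letters immediately to its left have total length at most $Ki$, and likewise on its right, whenever these letters exist.

By the one-sided maximal inequality, a word $w$ has at most $2\|w\|/K$ bad gaps. The same bound holds per period for the periodic sequence $\cdots www\cdots$.

Call $w=a_1\cdots a_n$ *heavy* if $\|w\|\ge K(n-1)/2$. Every word without a good interior gap is heavy. Put $\mathbf W(w)=\prod W(a_i)$. For large $K$,
$$\sum_{w\text{ heavy}}\mathbf W(w)e^{2\epsilon\|w\|}\le\sum_{n\ge0}e^{-\epsilon K(n-1)}\Big(\sum_{a\in A}W(a)e^{4\epsilon|a|}\Big)^n<\infty. \tag{3.1}$$

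We impose one more condition on $K$. Liouville measure induces a finite measure on the section $\mathsf v(R^-\times R^+)$. This measure is invariant under the first return map, and the return time is integrable by Kac's formula. By the maximal ergodic theorem, the vectors whose itinerary has a bad gap at the origin have measure $O(1/K)$. We take $K$ so large that the remaining vectors have positive measure.

Let $G$ consist of the words whose two end gaps are good, including the empty word. A *block* is a nonempty word in $G$ with no good interior gap. Let $\mathsf B$ be the set of blocks.

In any concatenation of blocks, the good gaps are exactly the ends of the blocks. Thus $G$ is the free monoid on $\mathsf B$. Cutting an arbitrary word at its first and last good gaps writes it as $u_1wu_2$, with $u_1,u_2$ heavy and $w\in G$. If there is no good gap, the whole word is heavy.

**Lemma 3.2.** *Let $e\ne w\in G$, $p\in B(o,1)$ and $q,q'\in B(wo,1)$. Let $c,c'$ be the geodesics starting at $p$ and passing through $q,q'$. Put $T=d(p,q)$. Then*
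$$d(\dot c(t),\dot c'(t))\le Ce^{-\kappa'(T-t)}\qquad(0\le t\le T).$$
*The same holds with $o$ and $wo$ interchanged.*

*Proof.* Let $c_0$ visit the prefixes of $w$ at times $t_0<\dots<t_n$, and put $f(t)=d(c_0(t),c)$. Then $f\le2$ on $[t_0,t_n]$. Lemma 2.1 gives
$$f(t_j)\le\tfrac1{10}\max\{f(t_{j-1}),f(t_{j+1})\}\qquad(0<j<n),$$
so $f(t_j)\le2\cdot10^{-\min(j,n-j)}$.

Since $w\in G$, we have $t_j-t_0\le(K+1)j$ and $t_n-t_j\le(K+1)(n-j)$. By convexity, $f(t)\le Ce^{-2\kappa'\min(t-t_0,t_n-t)}$. The same holds with $c'$ in place of $c$.

As $c$ and $c'$ start at the same point,
$$d(c(t),c'(t))\le2d\big(c(t),c'[0,\infty)\big)\le Ce^{-2\kappa'\min(t,T-t)}.$$
The left side is nondecreasing. For $t\le T/2$ we may therefore use its bound at $T/2$. This proves the estimate for footpoints, which implies the estimate for tangent vectors. ∎

Put $I(w)=\int_o^{wo}F_0$. Applying Lemma 3.2 twice gives
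$$\Big|\int_p^qF_0-I(w)\Big|\le C\qquad\big(w\in G,\ p\in B(o,1),\ q\in B(wo,1)\big). \tag{3.2}$$
Since blocks are heavy, (3.1) yields
$$\sum_{\omega\in\mathsf B}e^{I(\omega)+2\epsilon\|\omega\|}<\infty. \tag{3.3}$$
Now cut an arbitrary segment at its first and last visits, and at the first and last good gaps of the word between them. This gives
$$W^*(\gamma)\le C\sum W(\gamma_1)\mathbf W(u_1)e^{I(w)}\mathbf W(u_2)W(\gamma_2). \tag{3.4}$$
The sum runs over factorizations $\gamma=\gamma_1u_1wu_2\gamma_2$ in which $u_1,u_2$ are heavy, $w\in G$, and the five lengths $|\cdot|$ add up to $|\gamma|+O(1)$.

**Lemma 3.3.** *There is $\kappa>0$ such that, for all $u,w,v\in G$,*
$$|I(uwv)-I(uw)-I(wv)+I(w)|\le Ce^{-\kappa\|w\|}.$$
*The same holds with $|\cdot|$ in place of $I$.*

*Proof.* Let $m$ be the midpoint of $[uo,uwo]$. Take $p\in\{o,uo\}$ and $q\in\{uwo,uwvo\}$. By Lemma 3.2 for $w$, the point $m'\in[p,q]$ nearest to $m$ is within $r=Ce^{-\kappa'|w|/2}$ of $m$.

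The segments $[p,m]$ and $[p,m']$ are $O(r)$-close. If $p=o$, both meet $B(uo,1)$. By Lemma 3.2 for $u$, they are then also $Ce^{-\kappa'(|u|-t)}$-close at times $t\le|u|$. Their integrals therefore differ by $O((1+|w|)r^{\alpha/2})$. The same argument at $q$ gives
$$\int_p^qF_0=\int_p^mF_0+\int_m^qF_0+O\big((1+|w|)r^{\alpha/2}\big).$$
The main terms cancel in the alternating sum. For lengths, replace $F_0$ by $1$. ∎

### Transfer operators

Let $\Sigma=\mathsf B^{\mathbb N}$, with shift $\mathsf S$ and cylinders $[w]$. Write $x|_n=x_0\cdots x_{n-1}$, and let $x\wedge y$ be the longest common prefix of $x$ and $y$. By Lemma 2.2, the sets $x|_nU^+$ shrink to a point $\xi(x)$, and $x|_no\to\xi(x)$.

Let $\mathcal B$ be the Banach space of functions on $\Sigma$ with norm
$$\|f\|=\|f\|_\infty+\operatorname{Lip}f,\qquad\operatorname{Lip}f=\sup_{x\ne y}e^{\kappa\|x\wedge y\|}|f(x)-f(y)|.$$
For $u\in G$, define
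$$\phi_u(x)=\lim_n\big(I(u\,x|_n)-I(x|_n)\big),\qquad r_u(x)=\lim_n\big(d(o,u\,x|_no)-d(o,x|_no)\big)=b_{\xi(x)}(u^{-1}o).$$
By Lemma 3.3, these limits exist and satisfy
$$\operatorname{Lip}\phi_u+\operatorname{Lip}r_u+\|\phi_u-I(u)\|_\infty+\big\|r_u-|u|\big\|_\infty\le C. \tag{3.5}$$
Both are cocycles: $\phi_{uv}(x)=\phi_u(vx)+\phi_v(x)$, and similarly for $r$.

We use the Ruelle–Perron–Frobenius theorem for summable Hölder potentials on a countable full shift [MU, Chapter 2]. It applies by (3.3) and (3.5). It gives $\lambda>0$, a probability measure $\nu_0$, and a function $\varrho$ bounded away from $0$ and $\infty$, such that
$$\Big\|\lambda^{-n}\sum_{u\in\mathsf B^n}e^{\phi_u}f(u\,\cdot)-\nu_0(f)\varrho\Big\|_\infty\le Ce^{-\kappa'n}\|f\|.$$
Taking $f=1$ shows that $\log\varrho\in\mathcal B$.

We claim that $\lambda=1$. The function
$$s\mapsto\lim_n\frac1n\log\sum_{w\in\mathsf B^n}e^{I(w)-s|w|}$$
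is finite and convex on $(-\epsilon,\infty)$, hence continuous there. It equals $\log\lambda$ at $0$, and it is nonpositive for $s>0$ by Lemma 3.1. If $\lambda<1$, then $\sum_{w\in G}e^{I(w)+s|w|}<\infty$ for some small $s>0$. By (3.1) and (3.4), this contradicts the divergence in Lemma 3.1.

Set
$$\pi_u(x)=e^{\phi_u(x)}\frac{\varrho(ux)}{\varrho(x)},\qquad\mathcal L_s^nf(x)=\sum_{u\in\mathsf B^n}\pi_u(x)e^{-sr_u(x)}f(ux).$$
Then $\mathcal L_01=1$. The shift-invariant probability measure $\nu=\varrho\nu_0$ satisfies $\nu[u]\asymp\pi_u\asymp e^{I(u)}$. The operator $\mathcal L_s$ on $\mathcal B$ is holomorphic in $s$ for $\Re s>-\epsilon$.

Write $\langle\tau\rangle=2+|\tau|$. From (3.5),
$$\operatorname{Lip}(\mathcal L_{i\tau}^nf)\le C_1\langle\tau\rangle\|f\|_\infty+e^{-\kappa n}\operatorname{Lip}f. \tag{3.6}$$
Together with the uniform convergence above, this gives $\mathcal L_0$ a spectral gap on $\mathcal B$.

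## 4. Proof of Theorem B

The cylinders $[w]$ with $n\le|w|<n+1$ are pairwise disjoint, by (U2). So the sum of $e^{I(w)}$ over these words is bounded. Lemma 3.1, (3.1) and (3.4) now give
$$\sum_{n\le|\gamma|<n+1}W^*(\gamma)\le C. \tag{4.1}$$
Following Patterson, consider the measures on $\overline X=X\cup\partial X$ given by
$$\mu_{p,s}=s\sum_{\gamma\in\Gamma}e^{\int_p^{\gamma o}(F_0-s)}\delta_{\gamma o},\qquad0<s<1.$$
They are equivariant in $p$, and their masses are bounded by (4.1). Jensen's inequality gives
$$\sum_{w\in\mathsf B^n}e^{I(w)-s|w|}\ge C^{-1}\int e^{-s\|x|_n\|}\,d\nu\ge C^{-1}e^{-Csn}.$$
Hence the mass of $\mu_{o,s}$ is bounded below. Choose $s_n\to0$ such that $\mu_{o,s_n}\to\mu_o\ne0$. Since $\Gamma o$ is discrete, $\mu_o$ is carried by $\partial X$.

**Most of the mass lies on geodesics that return often.** Let $Y_k(p)$ be the set of $z\in\overline X$ with the following property: for every integer $i\ge k$ with $(i+1)^2<d(p,z)$, the geodesic from $p$ to $z$ meets $\overline{\mathcal O}$ during $[i^2,(i+1)^2]$. This set is compact.

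By equivariance, assume for the moment that $p\in B(o,D_0)$. If $\gamma o$ violates the condition for $i$, cut $[p,\gamma o]$ at times $i^2$ and $(i+1)^2$. The first pieces have total weight at most $C$, by (4.1). The middle pieces are idle and have total weight at most $Ce^{-\epsilon i}$. The last pieces have total weight at most $C/s$. Therefore
$$\mu_{p,s}\big(\overline X\setminus Y_k(p)\big)\le Ce^{-\epsilon k}, \tag{4.2}$$
uniformly in $p$ and $s$.

**The cocycle is continuous on these sets.** Fix $p,q,k$, and take $z\in Y_k(p)$ far from $p$ and $q$. Let $c$ run from $p$ to $z$. Let $q_t$ be the projection of $c(t)$ to the line through $q$ and $z$.

The function $f(t)=d(c(t),q_t)$ is nonincreasing up to time $d(p,z)$, and is at most $d(p,q)$ there. Lemma 2.1 for $\overline{\mathcal O}$ gives $L'$ such that $f(t)\le f(t-L')/2$ whenever $\dot c(t)\in\overline{\mathcal O}$ and $L'\le t\le d(p,z)-L'$. Thus $f(t)\le Ce^{-\kappa'\sqrt t}$, uniformly in $z$.

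It follows that $\int_p^{c(t)}F_0-\int_q^{q_t}F_0$ changes by at most $Ce^{-\kappa'\sqrt t}$ after time $t$. For fixed $t$, this expression is continuous in $z$. Hence
$$\Theta(z)=\int_p^zF_0-\int_q^zF_0$$
extends continuously to $Y_k(p)$, with boundary values $-C_\xi(p,q)$. In particular, these limits exist. By symmetry, $\Theta$ is continuous on $Y_k:=Y_k(p)\cup Y_k(q)$.

**Passing to the limit.** Take $q=o$. We have
$$\mu_{p,s}=e^{\Theta-s(d(p,\cdot)-d(o,\cdot))}\mu_{o,s}.$$
Any subsequence of $(s_n)$ has a further subsequence along which $\mu_{p,s_n}\to\mu'$ and $\mu_{o,s_n}|_{Y_k}\to\mu^k$ for every $k$. Continuity gives $\mu_{p,s_n}|_{Y_k}\to e^\Theta\mu^k$. By (4.2), $\mu^k\uparrow\mu_o$ and $e^\Theta\mu^k\uparrow\mu'$. Thus $\mu'=e^\Theta\mu_o$.

Consequently, for every $p$, the measures $\mu_{p,s_n}$ converge to the finite measure $\mu_p=e^{-C_\xi(p,o)}\mu_o$. Equivariance passes to the limit. Full support follows from minimality of the action on $\partial X$. ∎

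## 5. Quantitative non-integrability

**Lemma 5.1.** *There is $C$ such that, for every sufficiently small $\vartheta>0$, there are $x,x'\in\Sigma$ and words $u_n,u_n'\in\mathsf B^n$ with the following properties.*

1. *The lengths $\|\cdot\|$ of $u_n$, $u_n'$, $x|_n$ and $x'|_n$ are at most $Cn$.*
2. *We have $\xi(x)\ne\xi(x')$, and $u_n^{-1}o$ and $u_n'^{-1}o$ converge to distinct boundary points.*
3. *The numbers $\Delta_n=r_{u_n}(x)-r_{u_n}(x')-r_{u_n'}(x)+r_{u_n'}(x')$ satisfy*
$$C^{-1}\vartheta^2-Ce^{-\kappa'n}\le\Delta_n\le C\vartheta+Ce^{-\kappa'n}.$$

*Proof.* By the choice of $K$, a positive measure set of vectors in the section has a good gap at the origin. Kac's formula and Birkhoff's theorem apply to the first return map to this set. So there is a positive measure subset on which the itinerary is a bi-infinite sequence of blocks, and the first $n$ blocks in either direction have length at most $Cn$.

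Flow this subset for times in $[0,\epsilon_0]$ and apply Fubini's theorem. We obtain a point $z\in B(o,2\epsilon_0)$ and a positive measure set of such vectors in $S_zX$. Near a density point, for every small $\vartheta$, there are two of them at an angle in $[\vartheta,2\vartheta]$.

Let $c,c'$ be their geodesics, with $c(0)=c'(0)=z$. Let $x,x'$ be their futures, and let $u_n,u_n'$ be the last $n$ blocks of their pasts. Then (1) and (2) hold.

Put $\xi=\xi(x)$, $\xi'=\xi(x')$ and $\beta=b_\xi-b_{\xi'}$. The function $\beta$ is nonincreasing along rays to $\xi$, and nondecreasing along rays to $\xi'$. Moreover,
$$\Delta_n=\beta(u_n^{-1}o)-\beta(u_n'^{-1}o).$$
By Lemma 3.2, $|\nabla\beta|\le Ce^{-\kappa'n}$ within distance $\epsilon_0$ of these two points. We may therefore replace them by their projections $c(-T)$ and $c'(-T')$, where $T,T'\ge L$.

By monotonicity and comparison with a lower curvature bound,
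$$\beta(c(-T))-\beta(z)\ge\beta(c(-1))-\beta(z)\ge2-d(c(-1),c'(1))\ge C^{-1}\vartheta^2.$$
For the upper bound, let $c''$ be the line through $c(-T)$ ending at $\xi'$, and put $f(t)=d(c(t),c'')$. Convexity gives $f(-L)\le f(0)\le1$ and $d(c'(L),c'')\le f(0)$. Hence $f(L)\le f(0)+C\vartheta$, and Lemma 2.1 yields $f(0)\le C\vartheta$. If $z'\in c''$ is the point nearest to $z$, then
$$\beta(c(-T))\le\beta(z')\le\beta(z)+C\vartheta.$$
By symmetry, the same two bounds hold for $\beta(z)-\beta(c'(-T'))$. Adding them proves (3). ∎

On surfaces, a sharper estimate holds inside every cylinder. It is a form of Otal's interpretation of the cross-ratio as a symplectic area [Ot].

Apply Lemma 5.1 with one fixed $\vartheta$. Choose $k_0$ so that the words $\omega_1=x|_{k_0}$ and $\omega_2=x'|_{k_0}$ satisfy $\omega_1U^+\cap\omega_2U^+=\emptyset$. Put $\psi_N=r_{u_N}-r_{u_N'}$.

**Lemma 5.2.** *Suppose $\dim M=2$. There is a function $J:G\to(0,\infty)$, with $J(e)=1$, satisfying the following.*

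1. *$J(uw)\asymp J(u)J(w)$, and $e^{-C\|w\|}\le J(w)\le Ce^{-\kappa'\|w\|}$.*
2. *$|r_u(wx)-r_u(wy)|\le CJ(w)$ for all $u,w\in G$ and $x,y\in\Sigma$.*
3. *There is $c_0>0$ such that, for all large $N$ and all $w$ with $\|w\|$ sufficiently large in terms of $N$,*
$$|\psi_N(wx)-\psi_N(wy)|\ge c_0J(w)\qquad(x\in[\omega_1],\ y\in[\omega_2]).$$

*Proof.* Let $j(p,q)$ be the value at $q$ of the scalar Jacobi field along $[p,q]$ with initial data $(0,1)$. This is symmetric in $p,q$. Put $J(w)=1/j(o,wo)$ for $w\ne e$.

The logarithmic derivative $m=j'/j\ge0$ solves $m'=k-m^2$, where $-k$ is the curvature. Along two geodesics from the same point, subtracting these equations gives
$$|m(t)-\tilde m(t)|\le\int_0^t|k-\tilde k|.$$
In the setting of Lemma 3.2, the right side is at most $Ce^{-\kappa'(T-t)}$. Integrating and using symmetry gives
$$j(p,q)\asymp J(w)^{-1}\qquad\big(p\in B(o,1),\ q\in B(wo,1)\big). \tag{5.1}$$

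We have $m\le C$ after time $1$. Since the curvature is negative near $o$, we also have $m\ge C^{-1}$ on an interval of fixed length around each passage near an orbit point $\gamma o$. A word $w\in G$ has at least $\|w\|/K$ letters, so the size bounds in (1) follow.

For $z\in[p,q]$, the Wronskian identity reads
$$j(p,q)=j(p,z)\,j(z,q)\,(m_1+m_2),$$
where $m_1,m_2$ are the logarithmic derivatives at $z$ of the fields starting at $p$ and at $q$. Apply this on $[o,uwo]$, with $z$ the point nearest to $uo$. Together with (5.1), this completes (1).

Let $h$ be the geodesic orthogonal to $\mathsf v_0$ with $h(0)=o$. In (2) we may assume that $u,w\ne e$. Put $\xi=\xi(x)$, $\xi'=\xi(y)$ and $\beta=b_{w\xi}-b_{w\xi'}$.

The rays from $u^{-1}o$ to $w\xi$ and $w\xi'$ cross $h$ at parameters of size $O(\epsilon_0)$. The function $\beta$ is nonincreasing along the first ray and nondecreasing along the second. So there is $t_u$ between these parameters with
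$$r_u(wx)-r_u(wy)=\beta(u^{-1}o)=\beta(h(t_u)). \tag{5.2}$$

For $t=O(\epsilon_0)$, the rays from $h(t)$ to $w\xi$ and $w\xi'$ are nearly orthogonal to $h$. They cross the line $wh$ nearly orthogonally, at parameters $a(t)$ and $\tilde a(t)$ of size $O(\epsilon_0)$. The first variation formula, polar coordinates at $h(t)$, and (5.1) give
$$|(\beta\circ h)'(t)|\asymp\angle_{h(t)}(w\xi,w\xi')\asymp J(w)\,|a(t)-\tilde a(t)|. \tag{5.3}$$
Since $\beta(h(0))=0$, this proves (2).

For (3), by (5.2), (5.3) and the mean value theorem, it suffices to bound $|a-\tilde a|$ and $|t_{u_N}-t_{u_N'}|$ below by positive constants.

After applying $w^{-1}$, the two rays in (5.3) issue from a common point far from $o$ and cross $h$ at $a$ and $\tilde a$. By convexity, their tangent vectors there are $O(|a-\tilde a|)$-close. Their endpoints lie in the disjoint compact sets $\omega_1U^+$ and $\omega_2U^+$. This gives the first bound.

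The rays from $u_N^{-1}o$ and $u_N'^{-1}o$ to $w\xi$ are asymptotic. If they cross $h$ at nearby points, their tangent vectors there are close. By Lemma 5.1(2), these crossing points are therefore uniformly separated for large $N$. Finally, by convexity, the two crossing parameters used to define $t_u$ differ by $O(|u|/|w|)$. This gives the second bound once $\|w\|$ is large. ∎

## 6. Dolgopyat estimates

**Proposition 6.1.** *For each $\tau_0>0$ there is $C$ such that*
$$\|\mathcal L_{i\tau}^n\|\le C\langle\tau\rangle^Ce^{-n\mathfrak d(\tau)}\qquad(|\tau|\ge\tau_0,\ n\ge0).$$
*Here $\mathfrak d(\tau)=C^{-1}\langle\tau\rangle^{-C}$ in general, and $\mathfrak d(\tau)=C^{-1}$ if $\dim M=2$.*

Both cases use one identity. Suppose that $|f|^2\le H$. At a point $x$, write $\tilde f=\mathcal L_{i\tau}^nf$, $\bar H=\mathcal L_0^nH$ and $z_v=e^{-i\tau r_v(x)}f(vx)$. Then
$$\bar H-|\tilde f|^2=\sum_{v\in\mathsf B^n}\pi_v\big(H(vx)-|z_v|^2\big)+\sum_{v\in\mathsf B^n}\pi_v|z_v-\tilde f|^2.$$
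All the terms on the right are nonnegative. Suppose that $|\tilde f|^2>(1-\zeta)\bar H$ at $x$, that $\pi_u,\pi_{u'}\ge p_0$, and that $\zeta/p_0$ is small. The identity then gives
$$H(vx)\le4|f(vx)|^2\quad(v=u,u'),\qquad z_u/z_{u'}=1+O\big(\sqrt{\zeta/p_0}\big), \tag{6.1}$$
with an absolute implied constant.

### Proof in arbitrary dimension

Use the norm $\|f\|_\tau=\max\{\|f\|_\infty,\operatorname{Lip}f/(4C_1\langle\tau\rangle)\}$, and let $\|f\|_\tau\le1$.

Apply Lemma 5.1 with $\vartheta$ a small multiple of $\langle\tau\rangle^{-1}$, and with $n=\lceil C'\log\langle\tau\rangle\rceil$ for a large constant $C'$. Then
$$C^{-1}\langle\tau\rangle^{-2}\le|\tau\Delta_n|\le1,\qquad\pi_{u_n},\pi_{u_n'}\ge e^{-Cn}.$$
Suppose that $|\mathcal L_{i\tau}^nf|^2>1-\zeta$ at both $x$ and $x'$. Apply (6.1) with $H=1$, and use $|f(vx)-f(vx')|\le C\langle\tau\rangle e^{-\kappa n}$. We obtain
$$e^{i\tau\Delta_n}=1+O\big(\sqrt{\zeta e^{Cn}}+\langle\tau\rangle e^{-\kappa n}\big).$$
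This is impossible for $\zeta=\langle\tau\rangle^{-C''}$ with $C''$ large.

So $|\mathcal L_{i\tau}^nf|\le1-\zeta/2$ at one of the two points, say $x$. By (3.6), it is at most $1-\zeta/4$ on $[x|_m]$ for some $m=O(\log\langle\tau\rangle)$. By Lemma 5.1(1), $\pi_{x|_m}\ge e^{-Cm}$. Hence
$$\|\mathcal L_{i\tau}^{n+m}f\|_\infty\le1-\langle\tau\rangle^{-C}.$$
By (3.6), the same bound holds for $\|\mathcal L_{i\tau}^{n+m}f\|_\tau$. Iteration proves the general estimate.

### Proof for surfaces

By the general case, we may assume that $|\tau|$ is large. We will show that, for some fixed $N$,
$$\int|\mathcal L_{i\tau}^{kNk_0}f|^2\,d\nu\le2e^{-\kappa'k}\qquad(\|f\|\le1,\ k\ge C\log|\tau|). \tag{6.2}$$
This suffices. Indeed, for $f_1=\mathcal L_{i\tau}^{kNk_0}f$, the spectral gap and (3.6) give
$$\|\mathcal L_{i\tau}^kf_1\|_\infty\le\big\|\mathcal L_0^k|f_1|\big\|_\infty\le\nu(|f_1|)+C|\tau|e^{-\kappa'k}.$$
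A further $k$ iterates bound the Lipschitz seminorm, by (3.6). The range $k\le C\log|\tau|$ is absorbed by the power of $\langle\tau\rangle$.

To prove (6.2), replace $\mathsf B$ by $\mathsf B^{k_0}$ and $\mathcal L$ by $\mathcal L^{k_0}$, and index $u_N,u_N',\psi_N$ accordingly. Now $\omega_1$ and $\omega_2$ are single letters.

**Step 1: scales.** Put
$$D(w)=e^{-\kappa\|w\|}+|\tau|J(w),\qquad D(x,y)=D(x\wedge y).$$
By (3.5) and Lemma 5.2, there is $C_2\ge1$ such that, for all words $v,w$,
$$|\log\pi_v(x)-\log\pi_v(y)|+|\tau|\,|r_v(x)-r_v(y)|\le C_2D(x,y),\qquad D(wv)\le C_2D(w).$$
There are also numbers $\rho_N\to0$ such that $J(vw)\le\rho_NJ(w)$ and $D(vw)\le\rho_ND(w)$ for $v\in\mathsf B^N$.

Set $E=8C_2$ and $\epsilon_1=1/(4C_2^2)$. We will choose $N$ large, then $Q$ large, then $\zeta$ small, and finally take $|\tau|$ large.

An *atom* is a word $w$ with $|\tau|J(w)\le\epsilon_1$ such that no proper prefix has this property. The cylinders of atoms partition $\Sigma$. Write $x\sim y$ if $x$ and $y$ lie in the same such cylinder. Atoms have $O(\log|\tau|)$ letters and satisfy $\|w\|\ge C^{-1}\log|\tau|$.

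Take $\rho_N\le1/8$. For large $|\tau|$, atoms satisfy $D(w)\le2\epsilon_1$. So $x\sim y$ implies $C_2D(x,y)\le1/2$. It also implies $vx\sim vy$ for all $v\in\mathsf B^N$.

Call an atom *tame* if its last letter has length $\|\cdot\|\le Q$. By Lemma 5.2(1), tame atoms satisfy, for large $|\tau|$,
$$|\tau|J(w)\ge\delta_Q>0,\qquad D(w)\le2|\tau|J(w),$$
where $\delta_Q$ does not depend on $\tau$.

**Step 2: cancellation.** Call a pair $(f,H)$ *admissible* if $H$ is positive and bounded, $|f|^2\le H$, and, whenever $x\sim y$,
$$|\log H(x)-\log H(y)|\le ED(x,y),\qquad|f(x)-f(y)|\le E\sqrt{H(x)}\,D(x,y).$$
Put $\tilde f=\mathcal L_{i\tau}^Nf$ and $\bar H=\mathcal L_0^NH$. For $x\sim y$, termwise estimates and the Cauchy–Schwarz inequality give
$$\begin{aligned}|\log\bar H(x)-\log\bar H(y)|&\le(C_2+E\rho_N)D(x,y),\\ |\tilde f(x)-\tilde f(y)|&\le2(C_2+E\rho_N)\sqrt{\bar H(x)}\,D(x,y).\end{aligned} \tag{6.3}$$
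Both coefficients are at most $E/2$.

We claim that, for each tame atom $w$, the inequality $|\tilde f|^2\le(1-\zeta)\bar H$ holds throughout $[w\omega_1]$ or throughout $[w\omega_2]$.

Suppose it fails at some $x\in[w\omega_1]$ and some $y\in[w\omega_2]$. Apply (6.1) at both points to the words $u_N,u_N'$, with $p_0=p_0(N)$. For these two words $v$, admissibility gives $f(vy)/f(vx)=1+O(E\rho_ND(w))$. Hence
$$\big|e^{i\tau(\psi_N(x)-\psi_N(y))}-1\big|\le C\sqrt{\zeta/p_0}+CE\rho_N|\tau|J(w),$$
with $C$ absolute. On the other hand,
$$c_0|\tau|J(w)\le|\tau|\,|\psi_N(x)-\psi_N(y)|\le2C_2D(w)\le1.$$
These bounds are incompatible if $CE\rho_N<c_0/4$ and $C\sqrt{\zeta/p_0}<c_0\delta_Q/4$. This proves the claim.

Let $Y$ be the union of one such cylinder for each tame atom. Then $(\tilde f,(1-\zeta\mathbf 1_Y)\bar H)$ is admissible, provided $\zeta\le\min\{1/2,\delta_Q\}$. This follows from (6.3): if $x\sim y$ and $\mathbf 1_Y(x)\ne\mathbf 1_Y(y)$, then $x\wedge y$ is a tame atom, so $D(x,y)\ge\delta_Q$.

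If $\|f\|\le1$, then $(f,1)$ is admissible. Iterating produces sets $Y_1,\dots,Y_k$ such that
$$\int|\mathcal L_{i\tau}^{kN}f|^2\,d\nu\le\int\Pi\,d\nu,\qquad\Pi=\prod_{i=1}^k\big(1-\zeta\mathbf 1_{Y_i}\circ\mathsf S^{iN}\big). \tag{6.4}$$

**Step 3: tame atoms occur often.** Let $n_i(x)$ be the position in $x$ of the last letter of the atom containing $\mathsf S^{iN}x$. Call a position $n$ *active* if $n=n_i(x)$ for some $i\le k$ and $\|x_n\|\le Q$. This depends only on $x_0,\dots,x_n$. Let $\mathcal N(x)$ be the number of active positions.

Given any prefix, the conditional probability that the next letter is $\omega$ is comparable to $e^{I(\omega)}$. In particular, it is at least some $p_1>0$ for $\omega=\omega_1,\omega_2$. At an active position, the next letter therefore contributes a factor at most $1-\zeta$ to $\Pi$ with conditional probability at least $p_1$. Successive conditioning gives
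$$\int(1-\zeta p_1)^{-\mathcal N}\,\Pi\,d\nu\le1. \tag{6.5}$$

Suppose that $i<i'$ and $n_i=n_{i'}=n$. Minimality of atoms and Lemma 5.2(1) give
$$\epsilon_1<|\tau|J(x_{iN}\cdots x_{n-1})\le Ce^{-\kappa'(i'-i)}e^{C\|x_n\|}\epsilon_1.$$
Thus each position $n$ equals $n_i$ for at most $C_3\|x_n\|$ indices $i$. For $k\ge C\log|\tau|$, all the $n_i$ are less than $2kN$. Consequently,
$$k\le C_3Q\mathcal N+C_3\Xi,\qquad\Xi=\sum_{n<2kN}\|x_n\|\mathbf 1_{\{\|x_n\|>Q\}}.$$
Successive conditioning also gives
$$\int e^{\epsilon\Xi}\,d\nu\le\Big(1+C\sum_{\|\omega\|>Q}e^{I(\omega)+\epsilon\|\omega\|}\Big)^{2kN}.$$
By (3.3), we can choose $Q$ so that the right side is at most $e^{\epsilon k/(4C_3)}$. Then $\mathcal N\ge k/(2C_3Q)$ outside a set of measure at most $e^{-\epsilon k/(4C_3)}$. Together with (6.4) and (6.5), this proves (6.2). ∎

## 7. Proof of Theorem A

For $\Re s>0$, define
$$\mathcal D(s)=\sum_{c\in\mathcal C}\ell(c)e^{\int_cF_0-s\ell(c)},\qquad Z_n(s)=\sum_{w\in\mathsf B^n}f_w(w^\infty),\qquad f_w=\pi_we^{-sr_w}.$$
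These series converge by Lemma 3.1.

**Lemma 7.1.** *The function $\mathcal D(s)+\sum_{n\ge1}Z_n'(s)/n$ extends to a bounded holomorphic function on a half-plane $\Re s>-\kappa'$. The same holds if $\mathcal D$ is restricted to prime geodesics.*

*Proof.* Let $w$ be a nonempty word. By Lemma 2.2(1), it has fixed points in $\overline{R^-}$ and $\overline{R^+}$. The geodesic joining them is its axis, and projects to a closed geodesic $c_w$. For $w\in G$, applying (3.2) to powers of $w$ gives
$$f_w(w^\infty)=e^{\int_{c_w}F_0-s\ell(c_w)}.$$

We claim that either $c_w$ avoids $\mathcal O$, or its itinerary is exactly $\cdots www\cdots$. Visiting is an open condition, and for each $k$ the axis is a limit of geodesics in $w^{-k}R^-\times w^kR^+$. So the axis can visit only partial products of the periodic sequence. If it visits one of them, $\gamma$, then it visits $w^k\gamma$ for all $k\in\mathbb Z$. It then visits all the intermediate partial products too. This proves the claim.

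Conversely, a closed geodesic meeting $\mathcal O$ is regular, so it is the only closed geodesic in its free homotopy class. Its visits determine a cyclic word, which determines the geodesic. This word is primitive exactly when the geodesic is prime. If the periodic itinerary has a good gap, the cyclic word splits uniquely into blocks.

The series $-\sum Z_n'/n$ counts each primitive cyclic word in blocks once, and every other cyclic word in blocks with weight at most one. Its difference from $\mathcal D$ thus comes from three families.

1. *Members of $\mathcal C$ avoiding $\mathcal O$, and words $w$ for which $c_w$ avoids $\mathcal O$.* In each case, distinct objects give distinct elements $\gamma\in\Gamma$, with weight at most $W(\gamma)$. Lemma 3.1 applies.
2. *Periodic itineraries without a good gap.* Their periods are heavy words, so (3.1) applies.
3. *Proper powers $u^k$ with $u\in G$.* There are at least two blocks, by Lemma 5.1, so $\sup_{\omega,x}\pi_\omega(x)<1$. With (3.3), this gives $\pi_u\le e^{-\kappa'\|u\|}$. The weight of $u^k$ is therefore at most $Ce^{I(u)-\kappa'k\|u\|/2}$ for $k\ge2$. Lemma 3.1 applies again.

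Each family contributes a series that converges absolutely in a half-plane extending to the left of $0$. ∎

**Lemma 7.2.** *For some $\kappa'>0$, the function $\mathcal D(s)-1/s$ extends holomorphically to a neighbourhood of*
$$\{s=\sigma+i\tau:\ -\kappa'\mathfrak d(\tau)\le\sigma\le1\},$$
*and is $O(\langle\tau\rangle^C)$ on this set.*

*Proof.* We use Ruelle's telescoping argument, as in [PS1]. Put $x_w=w^\infty$, and choose $x_e\in\Sigma$ arbitrarily. Let $\hat w$ be $w$ with its last block removed.

For $w\in\mathsf B^k$, we have $\mathcal L_s^n\mathbf 1_{[w]}=\mathcal L_s^{n-k}f_w$. Telescoping the sums $\sum_{w\in\mathsf B^k}(\mathcal L_s^n\mathbf 1_{[w]})(x_w)$ in $k$ gives
$$Z_n(s)=\mathcal L_s^n1(x_e)+\sum_{k=1}^n\sum_{w\in\mathsf B^k}\big[\mathcal L_s^{n-k}f_w(x_w)-\mathcal L_s^{n-k}f_w(x_{\hat w})\big]. \tag{7.1}$$
The points $x_w$ and $x_{\hat w}$ share their first $k-1$ blocks. Also $\|\mathcal L_\sigma1\|_\infty\to1$ as $\sigma\to0$. So for small $|\sigma|$, (3.5) gives
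$$\sum_{w\in\mathsf B^k}\|f_w\|\le C\langle\tau\rangle e^{\kappa k/4}.$$
The $k$-th term in (7.1) is therefore at most $C\langle\tau\rangle e^{-3\kappa k/4}\|\mathcal L_s^{n-k}\|$.

*Near zero.* For $|s|\le4\tau_0$ with $\tau_0$ small, perturbation theory gives
$$\mathcal L_s^n=\lambda_s^n\mathsf P_s+O(e^{-\kappa'n}).$$
Here $\lambda_s$ and the rank one projection $\mathsf P_s$ are holomorphic, and $|\log|\lambda_s||\le\kappa/4$. Substitution in (7.1) gives $Z_n(s)=a(s)\lambda_s^n+O(e^{-\kappa'n})$, where
$$a(s)=\mathsf P_s1(x_e)+\sum_{k\ge1}\lambda_s^{-k}\sum_{w\in\mathsf B^k}\big[\mathsf P_sf_w(x_w)-\mathsf P_sf_w(x_{\hat w})\big]$$
is holomorphic.

For real $s$, the Ruelle–Perron–Frobenius theorem gives $\mathsf P_sf=m_s(f)h_s$, where $m_s$ is a finite measure and $m_s(h_s)=1$. The partial sums of $a(s)$ are then $\sum_{w\in\mathsf B^k}m_s[w]\,h_s(x_w)$, and these tend to $1$. Hence $a\equiv1$.

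It follows that $\sum Z_n/n+\log(1-\lambda_s)$ is holomorphic near $0$. Moreover,
$$\lambda_0'=-\int r_{x_0}(\mathsf Sx)\,d\nu(x)<0,$$
because $r_u\ge\|u\|/2-C$. After decreasing $\tau_0$, the only singularity of $-\sum Z_n'/n$ in this disc is thus a simple pole at $0$ with residue $1$.

*Away from zero.* Proposition 6.1 and (7.1) give
$$|Z_n(i\tau)|\le C\langle\tau\rangle^Ce^{-\kappa'n\mathfrak d(\tau)}\qquad(|\tau|\ge\tau_0).$$
We also have $|Z_n(s)|\le Ce^{\kappa n/4}$ for $|\sigma|\le\tau_0$.

Let $|\tau|\ge2\tau_0$. Apply the maximum principle to $\log|Z_n|$ on the left and right half-discs of radius $\tau_0$ about $i\tau$. Seen from $\sigma+i\tau$, the circular arc has harmonic measure $O(|\sigma|)$. Therefore, for small $|\sigma|$,
$$|Z_n(\sigma+i\tau)|\le C\langle\tau\rangle^C\exp\big(-\kappa'n\mathfrak d(\tau)+Cn|\sigma|\big).$$
So $\sum Z_n/n$ is holomorphic and polynomially bounded when $|\sigma|$ is at most a small multiple of $\mathfrak d(\tau)$. Cauchy's estimate gives the same for its derivative, and Lemma 7.1 gives it for $\mathcal D$. For the remaining $\sigma\in(0,1]$, use $|\mathcal D(s)|\le\mathcal D(\sigma)\le C/\sigma$. ∎

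*Proof of Theorem A.* Let
$$\Psi=\sum_c\ell(c)e^{\int_cF_0}\delta_{\ell(c)},$$
where the sum runs over $\mathcal C$ or over its prime members. This is a positive measure with Laplace transform $\mathcal D$.

For $\chi\in C_c^\infty(-2,2)$, put $\hat\chi(s)=\int\chi(t)e^{st}dt$. For $T\ge2$, Laplace inversion gives
$$\int\chi(t-T)\,d\Psi(t)-\int\chi=\frac1{2\pi i}\int_{\Re s=1}\Big(\mathcal D(s)-\frac1s\Big)e^{sT}\hat\chi(s)\,ds.$$
For $|\sigma|\le1$, we have $|\hat\chi(s)|\le C_k\|\chi\|_{C^k}\langle\tau\rangle^{-k}$. By Lemma 7.2, we can move the contour to $\sigma=-\kappa'\mathfrak d(\tau)$. On the new contour, $|e^{sT}|\le C\langle\tau\rangle^C\mathcal E_1(T)$, where $\mathcal E_1(T)=T^{-1}$ in general and $\mathcal E_1(T)=e^{-\kappa'T}$ for surfaces. Hence, for some fixed $k$,
$$\int\chi(t-T)\,d\Psi(t)=\int\chi+O\big(\|\chi\|_{C^k}\mathcal E_1(T)\big).$$

Approximate $\mathbf 1_{(0,h]}$ from above and below by smooth functions with transition width $r$. Positivity of $\Psi$ gives
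$$\Psi(T,T+h]=h+O\big(r+r^{-k}\mathcal E_1(T)\big),$$
uniformly in $h\in[0,1]$. Taking $r=\mathcal E_1(T)^{1/(k+1)}$ proves (1).

Now suppose that $P>0$, and decrease $\delta$ so that $\delta<P$. The weighted count up to length $T$ equals $\int_{(0,T]}e^{Pt}t^{-1}\,d\Psi(t)$. Integrating by parts on unit intervals and using (1), we find that it equals
$$\int_2^T\frac{e^{Pt}}t\,dt+O\Big(1+\sum_{2\le n\le T}\frac{e^{Pn}}n\,\mathcal E(n)\Big)=\operatorname{li}(e^{PT})\big(1+O(\mathcal E(T))\big).$$
This proves (2). ∎
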